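\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,geometry,parskip,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mI}{\mathcal{I}}
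\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\D}{^{\mathrm{D}}}
\newcommand{\OD}{^{\mathrm{OD}}}

\title{Local rigidity and finiteness of gapped phases of infinitely extended systems in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that translation-invariant fermion and spin systems on $\Z^2$, with a given bound on their super-polynomially decaying interactions and a bulk gap of at least $g$, fall into finitely many phases: two ground states that are close on one box of fixed size are automorphically equivalent. We also show that the spectral flow transports continuous paths of such ground states, so that the differentiability assumed in earlier work is automatic. Finally, an interaction has only finitely many translation-invariant ground states with gap $g$, which is a Goldstone theorem without a continuous symmetry.
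\end{abstract}

\section{Introduction}

The mathematical theory of gapped phases rests on the spectral flow, a locally generated cocycle of automorphisms that carries ground states along a gapped path of Hamiltonians \cite{HW,BMNS}. Moon and Ogata \cite{MO} constructed it from a gap of the infinite system alone, as is necessary in the presence of edge states. Becker, Teufel and Wesle \cite{BTW} extended this to lattice fermions and to super-polynomially decaying interactions. Both results assume that the ground state is differentiable along the path, with a quantitative bound on the derivative, and as pointed out in \cite{BTW}, this is not derived from the gap. Behind this assumption lies a more basic question. Does the gap make a state rigid, so that all gapped states which look alike locally belong to the same phase? Or can infinitely many phases accumulate while the gap stays open?

In one dimension, gapped ground states of finite-range interactions are equivalent to product states \cite{DFC}. In two dimensions, classifications are known for translation-invariant stabilizer codes \cite{Bombin,Haah} and for states that satisfy the entanglement bootstrap axioms and have a gappable boundary \cite{KR}. For general interacting systems in two dimensions it was, to our knowledge, not even known that there are only countably many translation-invariant phases of finite-range interactions.

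Here we answer the question for translation-invariant systems on $\Z^2$. Fix the on-site dimension, bounds $J=(J_\nu)$ on the decay norms of the interaction, and $g>0$. Let $\mG(J,g)$ be the set of pairs $(H,\w)$ consisting of an invariant interaction within these bounds and an invariant locally-unique gapped ground state with gap $g$. Invariance may refer to magnetic translations and may include on-site symmetries. Write
\begin{equation}\label{eq:dn}
d_n(\w,\w')\coloneqq\big\|(\w-\w')|_{\mA_{B_n}}\big\|
\end{equation}
for the distance of two states on the box of radius $n$. Our main result, Theorem~\ref{thm:main}, provides $n_1$ and $\theta_1>0$ such that, within $\mG(J,g)$,
\[
d_{n_1}(\w,\w')\le\theta_1\quad\Longrightarrow\quad \w=\w'\circ\alpha\ \text{ for a locally generated invariant automorphism }\alpha .
\]
No path between the two systems is assumed, and their interactions need not be close. Thus one reduced density matrix, known to finite precision, determines the phase, and $\mG(J,g)$ meets only finitely many phases. Theorem~\ref{thm:flow} replaces the differentiability assumption of \cite{MO,BTW} by continuity, which is automatic if the ground state is unique. Theorem~\ref{thm:goldstone} bounds the number of invariant gapped ground states of a single interaction.

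The proofs come from two competing estimates on the function $n\mapsto d_n$. If $\w'$ is nearly stationary for the dynamics of $H$, the gap implies $d_n\lesssim d_{n+2k}^{3/2}$ up to small errors, already when $k$ is a small power of $n$. So $d_n$ can only pass from small to large values abruptly. On the other hand, we prove that in every state of $\mG(J,g)$ the entropy of an $a\times b$ rectangle of size about $n$ is
\begin{equation}\label{eq:introarea}
S(a,b)=\lambda_1a+\lambda_2b+O(n^{1-\eps_0}).
\end{equation}
Strong subadditivity for the mixture of $\w$ and $\w'$, used in the manner of Kim \cite{Kim}, then shows that on large scales $d_n$ can only do so slowly. Hence it remains small. A Newton iteration, similar in spirit to the one in \cite{BHM}, turns this rigidity into an automorphism.

\begin{remark}\label{rem:credit}
The closest precedent for \eqref{eq:introarea} is the area law in the recent preprint \cite{OAI}. It concerns finite spin systems with finite-range interactions and a gap of the full finite-volume Hamiltonian, which a bulk gap does not provide. We use none of its results as an input, but we owe several ideas to it. Appendix~\ref{app:filters}, with its optimized nested filters and the resulting sub-volume bound, adapts the first stage of \cite{OAI} to our setting. The passage to positive local terms by taking absolute values also appears there. Proposition~\ref{prop:decoupling} is a counterpart of the collar estimate of \cite{OAI}, which is proved there with symmetric tensor powers, operator geometric means and a randomized scan. Our proof is different: it keeps the nested filters and cancels their leading energy cost by a local counterterm.
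\end{remark}

\begin{remark}
We assume neither frustration-freeness, nor local indistinguishability, nor an area law. Translation invariance and the dimension two are both used in an essential way, and we make no claim without them. We also do not identify the phases, and we do not claim that the gap of $H$ survives perturbations.
\end{remark}

Section~\ref{sec:setup} fixes the setting. Section~\ref{sec:results} states the main results and derives them from the rigidity estimate, which is the subject of Section~\ref{sec:rigidity}. The three appendices prove \eqref{eq:introarea}.

\section{Mathematical Setup}\label{sec:setup}

We use the framework of \cite{BTW} on $\Z^2$, with distances in the maximum norm. Let $B_n(x)$ be the box of radius $n$ around $x$, let $B_n\coloneqq B_n(0)$, and let $X^{+n}$ be the $n$-neighbourhood of a set $X$.

The algebra $\mA$ is either the CAR algebra with finitely many modes per site or the quasi-local algebra of a spin system. For finite $X$, the subalgebra $\mA_X$ consists of all $q^{|X|}\times q^{|X|}$ matrices. Its even part $\mA_X^+$ commutes with $\mA_{X^c}$. For spin systems every element counts as even. Let $\E_X$ be the trace-preserving conditional expectation onto $\mA_X$ \cite{AM}. For finite $Z$, products of Majorana operators, respectively of Weyl matrices, form a basis of $\mA_Z$ that is orthonormal for the tracial state. We call these $q^{2|Z|}$ unitaries \emph{monomials}. On even elements, $\E_{Z^c}$ is the average over conjugation by the monomials of $\mA_Z$.

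An interaction $\Phi$ assigns to each finite set $M$ a self-adjoint $\Phi(M)\in\mA_M^+$. The spaces $\mA_\infty$ and $\mP_\infty$ are defined by finiteness, for all $\nu\in\N_0$, of
\begin{align*}
\|A\|_{\nu,x}&\coloneqq\|A\|+\sup_{k\ge0}(1+k)^\nu\|A-\E_{B_k(x)}A\|,\\
\|\Phi\|_\nu&\coloneqq\sup_x\sum_{M\ni x}(1+\operatorname{diam}M)^\nu\|\Phi(M)\|.
\end{align*}
Let $\Phi_x$ be the sum of the terms centred at $x$, as in \cite[Definition~2.5]{BTW}. Then $\|\Phi_x\|_{\nu,x}\le3\|\Phi\|_\nu$, and the Liouvillian acts on $\mA_\infty$ as $\mL_\Phi A=\sum_x[\Phi_x,A]$. Conversely, even self-adjoint elements $h_x$ with $\sup_x\|h_x\|_{\nu,x}<\infty$ for all $\nu$ define an interaction in $\mP_\infty$ with the terms
\begin{equation}\label{eq:telescope}
\E_{B_0(x)}h_x\qquad\text{and}\qquad(\E_{B_n(x)}-\E_{B_{n-1}(x)})h_x,\quad n\ge1.
\end{equation}
For an interval $I$, the set $\mP^{(k)}_{\infty,I}$ consists of the families $(\Phi_s)_{s\in I}$ that are termwise $C^k$, with all derivatives up to order $k$ bounded in every $\|\cdot\|_\nu$. Each family in $\mP^{(0)}_{\infty,I}$ generates a unique cocycle of automorphisms through $\partial_v\alpha_{u,v}=\alpha_{u,v}\,\ii\mL_{\Phi_v}$. By \cite[Lemmas~2.3, 2.7 and 2.10]{BTW},
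\begin{gather}
\|[A,A']\|\le C_\nu\frac{\|A\|_{\nu,x}\|A'\|_{\nu,y}}{(1+|x-y|)^{\nu}}\quad(A\text{ even}),\qquad \|\mL_\Phi A\|\le C\|\Phi\|_3\|A\|_{5,x},\label{eq:btw1}\\
\|\alpha_{u,v}A\|_{\nu,x}\le p_\nu(|u-v|)\|A\|_{\nu,x},\label{eq:btw2}
\end{gather}
with polynomials $p_\nu$ that depend only on bounds for the norms of $\Phi_s$.

Throughout, $G$ is a group of parity-preserving automorphisms of $\mA$ with the following property. For each $\beta\in G$ there is a $z\in\Z^2$ such that $\beta(\mA_X)=\mA_{X+z}$ for all $X$, and every $z$ occurs. A state is \emph{invariant} if $\w\circ\beta=\w$ for all $\beta\in G$, and an interaction is invariant if $\beta(\Phi(M))=\Phi(M+z)$. Invariant states are even, because the average of $N$ disjointly supported translates of an odd local operator has norm $O(N^{-1/2})$.

\begin{definition}
For $J=(J_\nu)_{\nu\in\N_0}$ and $g>0$, let $\mG=\mG(J,g)$ be the set of pairs $(H,\w)$ of an invariant interaction with $\|H\|_\nu\le J_\nu$ for all $\nu$ and an invariant state such that
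\begin{equation}\label{eq:gap}
\w(A^*\mL_HA)\ge g\big(\w(A^*A)-|\w(A)|^2\big)\qquad\text{for all local }A.
\end{equation}
We refer to \eqref{eq:gap} by calling $\w$ a \emph{ground state with gap $g$}. Two invariant states are \emph{equivalent} if $\w=\w'\circ\alpha_{0,1}$ for the cocycle generated by a family of invariant interactions in $\mP^{(0)}_{\infty,[0,1]}$.
\end{definition}

If $(H,\w)\in\mG(J,g)$ and $\alpha=\alpha_{0,t}$ comes from such a cocycle, then by \eqref{eq:btw2} the family $(\alpha^{-1}H_x)_x$ and the state $\w\circ\alpha$ form an element of $\mG(J',g)$. Here $J'$ depends only on $J$ and on bounds for the generator.

Unless stated otherwise, constants $C,c>0$ and thresholds depend only on $q,J,g$. We write $O(k^{-\infty})$ for a quantity bounded by $C_\nu k^{-\nu}$ for every $\nu$.

Let $(H,\w)\in\mG$. We denote the GNS space and vector by $\mH$ and $\Omega$, and the GNS Hamiltonian again by $H$, so that $H\Omega=0$ and $H\ge g(1-|\Omega\rangle\langle\Omega|)$. The representation is irreducible, since its weak closure contains $\e^{\ii tH}$ \cite[Proposition~5.3.19]{BR} and hence $|\Omega\rangle\langle\Omega|$.

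Let $f_0$ and $f_1$ be the even and the odd weight function called $w$ and $W$ in \cite[Definition~B.1]{BTW}. Choose $f_2$ such that $E\mapsto\int f_2(t)\e^{\ii tE}\dd t$ is smooth, vanishes for $E\le0$ and equals $1/E$ for $E\ge g$. All three functions are integrable against every power of $|t|$. Define $A\D$, $\mI A$ and $\mJ A$ as $\int f(t)\,\e^{\ii t\mL_H}A\,\dd t$ with $f=f_0,f_1,f_2$ respectively. For $A\in\mA_\infty$ set $A\OD\coloneqq-\ii\mL_H\mI A$ and $A^\uparrow\coloneqq\mJ\mL_HA$. Then $A=A\D+A\OD$ \cite[Lemma~B.3]{BTW}, and the spectral theorem gives
\begin{equation}\label{eq:spectral}
A\D\Omega=\w(A)\Omega,\qquad H(\mJ A)\Omega=A^\uparrow\Omega=(A-\w(A))\Omega,\qquad(\mJ A)^*\Omega=(A^\uparrow)^*\Omega=0.
\end{equation}
Following Kitaev \cite[Appendix~D]{Kitaev}, put $h_x\coloneqq H_x\D-\w(H_x)$. Then $h_x\Omega=0$, the norms $\|h_x\|_{\nu,x}$ are bounded, and $\mL_HA=\sum_x[h_x,A]$ because $\mL_H$ commutes with its own dynamics.

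\begin{lemma}\label{lem:local}
Let $n,k\ge1$ and let $A\in\mA_{B_n}^+$ be a contraction. Each of $A\D$, $\mI A$, $\mJ A$ and $A^\uparrow$ differs from its image under $\E_{B_{n+k}}$ by $n^4O(k^{-\infty})$. The first three have norm at most $C$, and $\|A^\uparrow\|\le Cn^2$. Moreover,
\begin{equation}\label{eq:cluster}
|\w(AA')-\w(A)\w(A')|\le n^4O(k^{-\infty})\|A'\|\qquad\text{for }A'\in\mA^+_{B_{n+k}^c}.
\end{equation}
\end{lemma}
\begin{proof}
The Lieb--Robinson bound of \cite[Theorem~6]{TW}, taken to infinite volume as in \cite[Appendix~A]{BTW}, gives $\|[\e^{\ii t\mL_H}A,A']\|\le p_\nu(|t|)\,n^2k^{-\nu}\|A'\|$ for all $A'$ supported outside $B_{n+k}$, with polynomials $p_\nu$. Averaging over monomials $A'$ and integrating in $t$ proves the claims for $A\D$, $\mI A$ and $\mJ A$. The claims for $A^\uparrow$ follow because $\|\mL_HA\|\le Cn^2$ and $\|(1-\E_{B_{n+k}})\mL_HA\|\le n^2O(k^{-\infty})$. By \eqref{eq:spectral}, the left side of \eqref{eq:cluster} equals $|\w([A',A^\uparrow])|$.
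\end{proof}

The next lemma replaces an operator that is small on a clustering state by one that is small in norm.

\begin{lemma}\label{lem:uhlmann}
Let $\w$ be an even pure state and $n\le n'$. Suppose that $|\w(AA')-\w(A)\w(A')|\le\eta$ for all contractions $A\in\mA^+_{B_n}$ and $A'\in\mA^+_{B_{n'}^c}$. Then for every $A\in\mA^+_{B_n}$ there is a $v\in\mA^+_{B_{n'}}$ with $\|v\|\le\|A\Omega\|$ and $\|(A-v)\Omega\|\le\sqrt\eta\,\|A\|$.
\end{lemma}
\begin{proof}
Factorize $\mH$ so that $\mA_{B_{n'}}$ is the full algebra of the first factor. Let $\rho$ and $\rho'$ be the reduced density operators of $A\Omega$ and $\|A\Omega\|\Omega$ on the second factor. Both are even, and by irreducibility the even operators on that factor form the weak closure of $\mA^+_{B_{n'}^c}$. The hypothesis, applied to $A^*A$, therefore gives $\|\rho-\rho'\|_1\le\eta\|A\|^2$. By Uhlmann's theorem and the Powers--St{\o}rmer inequality there is a unitary $U\in\mA_{B_{n'}}$ with
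\[
\big\|A\Omega-\|A\Omega\|U\Omega\big\|^2\le\|\rho^{1/2}-\rho'^{1/2}\|_2^2\le\|\rho-\rho'\|_1 .
\]
Take for $v$ the even part of $\|A\Omega\|U$.
\end{proof}

\section{Main Results}\label{sec:results}

The proofs in this section use Proposition~\ref{prop:rigid} and Lemma~\ref{lem:diagonal} from the next section.

\begin{theorem}\label{thm:main}
There are $n_1\in\N$ and $\theta_1>0$, depending only on $q,J,g$, such that the following holds. If $(H,\w),(H',\w')\in\mG(J,g)$ and $d_{n_1}(\w,\w')\le\theta_1$, then $\w$ and $\w'$ are equivalent. In particular, the states in $\mG(J,g)$ fall into finitely many equivalence classes, and their number is bounded in terms of $q,J,g$.
\end{theorem}
\begin{proof}
The second statement follows from the first, since the state space of $\mA_{B_{n_1}}$ is compact. We prove the first by a Newton iteration.

\emph{Scales.} By Lemma~\ref{lem:local} there is a decreasing function $\eta(k)=O(k^{-\infty})$ that bounds the following three quantities throughout $\mG$: the correlations between even contractions in $B_{2k}$ and in $B_{3k}^c$, the norm of $(1-\E_{B_k})h_0$, and the norm of $(1-\E_{B_{5k}})\mI(A^\uparrow)$ for contractions $A\in\mA^+_{B_{4k}}$. Put $\delta_j\coloneqq\exp(-(5/4)^j)$ and $k_0\coloneqq1$, and let $k_j$ be the least integer with
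\[
k_j\ge2^jk_{j-1}\qquad\text{and}\qquad\eta(k_j)\le\delta_j^4 .
\]
Then $k_j=\delta_j^{-o(1)}$ as $j\to\infty$. Call an invariant interaction $K_j$ \emph{admissible} if its only terms sit on the boxes $B_{5k_j}(x)$ and have norm at most $\delta_j^{1/2}$. Given admissible $K_j$ for $j\ge j_0$, define
\[
\w_{j_0}\coloneqq\w',\qquad\w_{j+1}\coloneqq\w_j\circ\e^{-\ii\mL_{K_j}},\qquad\Phi_t\coloneqq-\sum_{j\ge j_0}2^j\varphi\big(2^j(1-t)\big)K_j ,
\]
where $\varphi\ge0$ is a fixed smooth function with support in $(\frac12,1)$ and integral one. Since $2^j\|K_j\|_\nu\to0$ for every $\nu$, the family $(\Phi_t)$ lies in $\mP^{(0)}_{\infty,[0,1]}$, with bounds that depend neither on $j_0$ nor on the choice of the $K_j$. Moreover $\w_j=\w'\circ\alpha_j$ with $\alpha_j\coloneqq\alpha_{0,1-2^{1-j}}$. So all states $\w_j$ that can arise belong to a single class $\mG'\supseteq\mG$, and we apply Section~\ref{sec:rigidity} to this class.

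We claim that, if $j_0$ is large, the $K_j$ can be chosen such that
\begin{equation}\label{eq:induction}
d_n(\w,\w_j)\le\delta_j\,n^5\qquad\text{for all }n\ge1,\ j\ge j_0 .
\end{equation}
This gives $\w'\circ\alpha_{0,1}=\lim_j\w_j=\w$. Once $j_0$ is fixed, \eqref{eq:rigid2} yields \eqref{eq:induction} for $j=j_0$ if $n_1$ is large and $\theta_1$ is small. Assume \eqref{eq:induction} for some $j$. Abbreviate $\delta=\delta_j$ and $k=k_j$, let $\Omega_j$ be the GNS vector of $\w_j$, and write $\lesssim$ for an inequality up to a factor $\delta^{-o(1)}$. All quasi-local maps refer to $H$.

\emph{The generator.} The automorphism $\alpha_j$ is generated by terms of diameter at most $10k_{j-1}$, and $\sum_ik_i^4\delta_i^{1/2}<\infty$. By the finite-range Lieb--Robinson bound \cite{NSY}, it maps even contractions supported in $B_k$ to operators in $B_{2k}$, and those supported in $B_{4k}^c$ to operators in $B_{3k}^c$, up to errors $Ck^2\e^{-c2^j}\le\delta^4$. Hence the correlations of $\w_j$ between $B_k$ and $B_{4k}^c$ are at most $C\delta^4$. Also $\|h_0\Omega_j\|\lesssim\delta$ by \eqref{eq:hsmall} and \eqref{eq:induction}. Lemma~\ref{lem:uhlmann}, applied to $\E_{B_k}h_0$, provides $v_0\in\mA^+_{B_{4k}}$ with
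\begin{equation}\label{eq:v}
\|v_0\|\lesssim\delta,\qquad\|(h_0-v_0)\Omega_j\|\le C\delta^2 .
\end{equation}
The set of such $v_0$ is compact, convex and invariant under the elements of $G$ with $z=0$. We take its element of least Hilbert--Schmidt norm, which is fixed by them. Its translates $v_x$ are then well defined and satisfy \eqref{eq:v} with $h_x$. Since $\w_j(h_x)$ is real, \eqref{eq:induction} and \eqref{eq:v} give $|\Im\w(v_x)|\lesssim\delta^2$. Put
\[
u_x\coloneqq v_x^\uparrow+(v_x^\uparrow)^*,\qquad K_j(B_{5k}(x))\coloneqq\E_{B_{5k}(x)}\mI u_x .
\]
Then $u_x\Omega=(v_x-\w(v_x))\Omega$ by \eqref{eq:spectral}. The terms of $K_j$ have norm $\lesssim\delta$, so $K_j$ is admissible.

\emph{The new error.} Let $m\coloneqq\lceil\delta^{-1/100}\rceil$ and let $A\in\mA^+_{B_m}$ be a contraction. In
\[
\w_j(A\OD)=-\ii\sum_x\w_j([h_x,\mI A])
\]
we may restrict the sum to $|x|\le3m$ and replace $\mI A$ by $A'\coloneqq\E_{B_{2m}}\mI A$, at a cost $O(m^{-\infty})$. Up to errors $\lesssim\delta^2m^5$, we have
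\[
\w_j([h_x,A'])\approx\w_j(v_x^*A'-A'v_x)\approx\w(v_x^*A'-A'v_x)\approx\w([u_x,\mI A])=-\w([\mI u_x,A]).
\]
The last equality holds because $\w$ is stationary and $f_1$ is odd. Furthermore, $|\w_j(A\D)-\w(A)|\le C(\delta m^5)^{3/2}$ by \eqref{eq:diag}. Adding the two parts gives
\[
\w_j(A)=\w(A)+\ii\,\w(\mL_{K_j}A)+O(\delta^{7/5}).
\]
On the other hand $\|\mL_{K_j}^2A\|\lesssim\delta^2m^4$ and $|(\w_j-\w)(\mL_{K_j}A)|\lesssim\delta^2m^7$, so that
\[
\w_{j+1}(A)=\w_j(A)-\ii\,\w(\mL_{K_j}A)+O(\delta^{7/5}).
\]
Thus $d_m(\w,\w_{j+1})\le C\delta^{7/5}$. Now \eqref{eq:rigid2} gives $d_n(\w,\w_{j+1})\le Cm^2\delta^{7/5}n^5\le\delta^{5/4}n^5$ for all $n$, provided that $j_0$ is large. This is \eqref{eq:induction} for $j+1$.
\end{proof}

\begin{remark}
The equivalence classes are phases in the usual sense. If $\w=\w'\circ\alpha_{0,1}$, we can transport $H'$ by $\alpha_{0,t}^{-1}$ and then interpolate linearly to $H$. This connects the two systems in $\mP_\infty$ with gap $g$ throughout. Conversely, by Theorem~\ref{thm:main} a weak$^*$-continuous path of states in some $\mG(J,g)$ never leaves its class, however irregular the interactions along it may be. Since countably many sets $\mG(J,g)$ contain all invariant gapped systems with finite-range interactions, these systems form only countably many phases.
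\end{remark}

When the interaction is differentiable along the path, the equivalence is implemented by the spectral flow.

\begin{theorem}\label{thm:flow}
Let $(H_s)_{s\in I}\in\mP^{(1)}_{\infty,I}$ be a family of invariant interactions, and let $\w_s$ be an invariant ground state of $H_s$ with gap $g$ for each $s$. Assume that $s\mapsto\w_s$ is weak$^*$-continuous, which is automatic if each $H_s$ has only one such state. Then $s\mapsto\w_s(A)$ is differentiable for every $A\in\mA_\infty$, with $|\partial_s\w_s(A)|\le C\|A\|_{5,0}$, and
\[
\w_t=\w_s\circ\alpha_{s,t}\qquad\text{for all }s,t\in I,
\]
where $\alpha$ is the spectral flow of \cite{BTW}, generated by $(-\mI_s(H_s'))_{s\in I}$.
\end{theorem}
\begin{proof}
Invariance and \eqref{eq:gap} pass to weak$^*$ limit points of $\w_t$ as $t\to s$. So uniqueness implies continuity, by compactness of the state space.

Fix $s$. By continuity, Proposition~\ref{prop:rigid} applies to $\w_s$ and $\w_t$ for $t$ near $s$, and gives $d_n(\w_s,\w_t)\le C|t-s|n^5$. Expanding $A\in\mA_\infty$ as in \eqref{eq:telescope}, we obtain
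\begin{equation}\label{eq:lipschitz}
|\w_t(A)-\w_s(A)|\le C|t-s|\,\|A\|_{7,0}.
\end{equation}
Let $A$ be even and local, and split it with respect to $H_s$. Since $\w_t\circ\mL_{H_t}=0$,
\[
\w_t(A)-\w_s(A)=\big(\w_t(A\D)-\w_s(A)\big)+\ii\,\w_t(\mL_{H_t-H_s}\mI_sA).
\]
The first term is $O(|t-s|^{5/4})$, by \eqref{eq:diag} with $k=\lceil|t-s|^{-1/30}\rceil$. The map $t\mapsto\mL_{H_t}\mI_sA$ is differentiable in norm \cite[Lemma~C.2]{BTW}. Hence
\[
\partial_s\w_s(A)=\ii\,\w_s(\mL_{H_s'}\mI_sA).
\]
For odd $A$ both sides vanish. The right side is bounded by $C\|A\|_{5,0}$, and \eqref{eq:lipschitz} extends the formula to $\mA_\infty$. Differentiability with such a bound is assumption (iii) of \cite[Theorem~3.2]{BTW}. The other two assumptions are $(H_s)\in\mP^{(1)}_{\infty,I}$ and the uniform gap, and the conclusion is $\w_t=\w_s\circ\alpha_{s,t}$.
\end{proof}

The Goldstone theorem of \cite{BTW} excludes continuous families of gapped ground states that arise from a symmetry. For invariant states in two dimensions, the origin of the family is irrelevant.

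\begin{theorem}\label{thm:goldstone}
The number of invariant ground states with gap $g$ of an invariant interaction with $\|H\|_\nu\le J_\nu$ is bounded in terms of $q,J,g$. Moreover, every weak$^*$-continuous path of invariant gapped ground states of $H$ is constant, even if the gaps are not bounded below.
\end{theorem}
\begin{proof}
By \eqref{eq:rigid1}, two different states with gap $g$ satisfy $d_{n_0}>\theta$. Compactness of the state space of $\mA_{B_{n_0}}$ bounds their number. Hence $H$ has only countably many invariant gapped ground states, and a continuous function $s\mapsto\w_s(A)$ with countable range is constant.
\end{proof}

\section{The Rigidity Estimate}\label{sec:rigidity}

In this section $(H,\w),(H',\w')\in\mG$ and $d_n=d_n(\w,\w')$. The quasi-local maps and the $h_x$ refer to $(H,\w)$, and $\Omega'$ is the GNS vector of $\w'$. Since both states are even, $d_n$ can be computed on even operators. We give the main argument first and the two lemmas it needs afterwards.

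\begin{proposition}\label{prop:rigid}
There are $n_0\in\N$ and $\theta>0$ such that $d_{n_0}\le\theta$ implies, for all $n,k\ge1$,
\begin{align}
d_n&\le C\|H-H'\|_3\,n^5,\label{eq:rigid1}\\
d_n&\le\big(Ck^2d_k+O(k^{-\infty})\big)\,n^5.\label{eq:rigid2}
\end{align}
\end{proposition}
\begin{proof}
Let $\sigma>0$ be any number such that
\begin{equation}\label{eq:defect}
|\w'(A\OD)|\le\sigma n^5\qquad\text{for all $n\ge1$ and all contractions }A\in\mA^+_{B_n}.
\end{equation}
We show that $d_n\le C\sigma n^5$. We may assume $\sigma\le1$. By \eqref{eq:diag},
\begin{equation}\label{eq:threshold}
d_n\le2d_{n+2k}^{3/2}+\sigma n^5+n^4O(k^{-\infty}).
\end{equation}
We choose $\theta$ small and then $n_0$ large. Suppose that $n\ge n_0$, $d_n\le\theta$ and $\sigma(2n)^5\le\theta/4$, and put $k=\lceil n^{\eps_0/2}\rceil$. Lemma~\ref{lem:slow} gives $d_{n+1+4k}\le3\theta^{1/2}$. Two applications of \eqref{eq:threshold} give
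\[
d_{n+1+2k}\le C\theta^{3/4},\qquad d_{n+1}\le C\theta^{9/8}+\theta/2\le\theta .
\]
By induction, $d_n\le\theta$ for all $n\le n_*\coloneqq\frac12(\theta/4\sigma)^{1/5}$.

Let $D\coloneqq\sup\{d_n/n^5:n\ge\sigma^{-1/15}\}$ and consider $n\ge\sigma^{-1/15}$. If $3n>n_*$, then $d_n\le2\le C\sigma n^5$. Otherwise \eqref{eq:threshold} with $k=n$ gives $d_n\le(2\cdot3^5\theta^{1/2}D+C\sigma)n^5$. For small $\theta$ it follows that $D\le C\sigma$. For the remaining $n$ we use \eqref{eq:threshold} with $k=\lceil\sigma^{-1/15}\rceil$. Since $d_{n+2k}\le d_{3k}\le C\sigma^{2/3}$, this gives $d_n\le C\sigma n^5$ as well.

It remains to find $\sigma$. A contraction $A\in\mA^+_{B_n}$ satisfies $\|\mI A\|_{\nu,0}\le C_\nu n^\nu$ by \eqref{eq:btw2}. Since $\w'\circ\mL_{H'}=0$, we have $\w'(A\OD)=-\ii\w'(\mL_{H-H'}\mI A)$, and \eqref{eq:btw1} proves \eqref{eq:rigid1}. Alternatively, write $\w'(A\OD)=-\ii\sum_x\w'([h_x,\mI A])$. By \eqref{eq:btw1}, the terms with $|x|>nk$ add up to $n^2O(k^{-\infty})$. By invariance, each of the others is at most $C\|h_0\Omega'\|$. Now \eqref{eq:hsmall} proves \eqref{eq:rigid2}.
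\end{proof}

The first lemma is a finite-difference form of the parallel transport condition of \cite{MO,BTW}.

\begin{lemma}\label{lem:diagonal}
For all $n,k\ge1$ and all contractions $A\in\mA^+_{B_n}$,
\begin{align}
|\w'(A\D)-\w(A)|&\le2d_{n+2k}^{3/2}+n^4O(k^{-\infty}),\label{eq:diag}\\
\|h_0\Omega'\|&\le Cd_k+O(k^{-\infty}).\label{eq:hsmall}
\end{align}
\end{lemma}
\begin{proof}
Let $\eta$ stand for any quantity of size $n^4O(k^{-\infty})$, and put $F\coloneqq\E_{B_{n+k}}A\D-\w(A)$. Then $\|F\|\le2$, and $\|F\Omega\|,\|F^*\Omega\|\le\eta$ by \eqref{eq:spectral} and Lemma~\ref{lem:local}. Lemmas~\ref{lem:local} and~\ref{lem:uhlmann} for $\w'$ provide $v\in\mA^+_{B_{n+2k}}$ with $\|v\|\le\|F\Omega'\|$ and $\|(F-v)\Omega'\|\le\eta$. Therefore
\[
\|F\Omega'\|^2\le|(\w'-\w)(v^*F)|+|\w(v^*F)|+\eta\|F\Omega'\|\le(2d_{n+2k}+\eta)\|F\Omega'\|.
\]
So $\|F\Omega'\|\le2d_{n+2k}+\eta$. Applied to a multiple of $\E_{B_k}H_x$ at $x=0$, this gives \eqref{eq:hsmall} after renaming $k$.

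Let $\rho$ and $\rho'$ be the density matrices of the two states on $B_{n+k}$. In the Hilbert--Schmidt inner product,
\[
\w'(F)=\langle\rho'^{1/2}-\rho^{1/2},F\rho'^{1/2}\rangle+\langle F^*\rho^{1/2},\rho'^{1/2}\rangle .
\]
By the Powers--St{\o}rmer inequality, $|\w'(F)|\le d_{n+k}^{1/2}\|F\Omega'\|+\eta$. This proves \eqref{eq:diag}.
\end{proof}

The second lemma rests on the following entropy estimate, which is proved in the appendices. Let $S(a,b)$ be the entropy of an invariant state on a rectangle of $a\times b$ sites. By strong subadditivity it is concave in each variable. Being nonnegative, it is therefore also nondecreasing.

\begin{proposition}\label{prop:area}
There is an $\eps_0\in(0,1)$, depending only on $q,J,g$, such that for each $(H,\w)\in\mG$ there are numbers $\lambda_1,\lambda_2$ with
\[
|S(a,b)-\lambda_1a-\lambda_2b|\le Cn^{1-\eps_0}\qquad\text{for all }n\ge1\text{ and }a,b\in[n,4n].
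\]
\end{proposition}

\begin{lemma}\label{lem:slow}
For all $n,k\ge1$ we have $d_{n+k}^2\le4d_n+Ckn^{-\eps_0}$.
\end{lemma}
\begin{proof}
The state $\bar\w\coloneqq\frac12(\w+\w')$ is invariant, and $\chi\coloneqq S_{\bar\w}-\frac12(S_\w+S_{\w'})$ takes values in $[0,\log2]$. So Proposition~\ref{prop:area} also holds for $\bar\w$, with the averaged coefficients.

Let $n$ be large and $a,b\in[2n,3n]$. For each of the three states, concavity places $S(a+1,b)-S(a,b)$ between the difference quotients over $[n,a]$ and over $[a,4n]$. Both equal $\lambda_1+O(n^{-\eps_0})$. The coefficients cancel in $\chi$, and the same argument applies to the second variable. Hence $\chi_n\coloneqq\chi(B_n)$ satisfies $\chi_{n+1}\le\chi_n+Cn^{-\eps_0}$.

It remains to see that $d_n^2/8\le\chi_n\le d_n/2$. Let $\rho,\rho',\bar\rho$ be the density matrices on $B_n$. In terms of the relative entropy, $\chi_n$ is the minimum of $\frac12D(\rho\|\tau)+\frac12D(\rho'\|\tau)$ over density matrices $\tau$, attained at $\bar\rho$. The lower bound is thus Pinsker's inequality. For the upper bound take $\tau=(\bar\rho+\frac12|\rho-\rho'|)/(1+d_n/2)$, which satisfies $\rho,\rho'\le(1+d_n/2)\tau$.
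\end{proof}

\appendix

\section{Nested Filters and a Sub-Volume Bound}\label{app:filters}

This appendix adapts the first stage of \cite{OAI}; see Remark~\ref{rem:credit}. Fix $(H,\w)\in\mG$. We write $S(X)$ for the entropy of $\w$ on a finite set, $S(Z|Y)\coloneqq S(Z\cup Y)-S(Y)$, and $s(n)\coloneqq S(n,n)$. For every even state and disjoint sets $Z,Y,Y'$, strong subadditivity and weak monotonicity state that
\begin{equation}\label{eq:ssa}
S(Z|Y\cup Y')\le S(Z|Y),\qquad S(Z|Y)+S(Z|Y')\ge0 .
\end{equation}
In particular $|S(Z|Y)|\le S(Z)$. We also use monotonicity of the relative entropy, and Fannes' inequality in the form $|S(\rho)-S(\rho')|\le C|X|\,\|\rho-\rho'\|_1^{1/2}$ for density matrices on $X$; see \cite{Watrous}. For fermions, each of these inequalities reduces to the spin case by a Jordan--Wigner ordering in which the sets involved are intervals.

All vectors below are even, and for a unit vector we write $\phi(A)=\langle\phi,A\phi\rangle$. Each finite set $X$ factorizes the Hilbert space, with $\mA_X$ the full algebra of the first factor. Every monomial is a tensor product of two unitaries for this factorization. We say that $X$ \emph{splits} $Z$ if $Z$ meets both $X$ and $X^c$.

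\begin{lemma}\label{lem:threelines}
Let $X_1\subseteq\dots\subseteq X_m$ be finite, and let $\phi$ be a unit vector with marginals $\rho_j$ on $X_j$. Let $\sigma_j\in\mA^+_{X_j}$ be positive definite with $[\sigma_j,\rho_j]=0$, $\rho_j\le2\sigma_j$ and $\Tr\sigma_j\le2$. For $A\in\mA_Z$, the function
\[
F(z)\coloneqq\phi\big(\sigma_m^{z_m}\cdots\sigma_1^{z_1}A\,\sigma_1^{-z_1}\cdots\sigma_m^{-z_m}\big),\qquad z\in\mathbb C^m,
\]
depends only on those $z_j$ for which $X_j$ splits $Z$. Let $|z|_Z$ be the sum of their moduli. If $|z|_Z\le c/|Z|$, then $|F(z)|\le2\|A\|$. If in addition $A=A^*$ and $z$ is real, then $|\Re F(z)-F(0)|\le C\|A\|\,|Z|^2|z|_Z^2$.
\end{lemma}
\begin{proof}
The inner factors with $X_j\cap Z=\emptyset$ commute with $A$. The outer factors with $Z\subseteq X_j$ cancel one after another, because $[\sigma_j,\rho_j]=0$.

For imaginary $z$ we have $|F|\le\|A\|$. Now let $\Re z_j=\pm\frac12$ for one $j$, with all other variables imaginary. The unitaries with larger index do not change the marginal of $\phi$ on $X_j$, and those with smaller index lie in $\mA_{X_j}$. Expand $A$ in monomials, with coefficients bounded by $\|A\|$. For a suitable unitary $U\in\mA_{X_j}$, each monomial contributes at most
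\[
\|\rho_j^{1/2}\sigma_j^{z_j}U\sigma_j^{-z_j}\rho_j^{1/2}\|_1\le\|\rho_j^{1/2}\sigma_j^{1/2}\|_1\,\|\sigma_j^{-1/2}\rho_j^{1/2}\|\le2 .
\]
By the three-lines theorem, $\log\sup_{\Im z}|F|$ is convex in $\Re z$. Hence $|F(z)|\le\|A\|(2q^{2|Z|})^{2|z|_Z}$ for $|z|_Z\le\frac12$, which is the first bound. For $A=A^*$ and real $z$, the function $\lambda\mapsto F(\lambda z)$ is real on the imaginary axis, so its linear Taylor coefficient is imaginary. The second bound follows from Cauchy's estimates, after decreasing $c$.
\end{proof}

Given $X_1\subseteq\dots\subseteq X_m$, weights $a_j>0$ and a vector $\Psi\ne0$, define
\[
N(\Psi)\coloneqq\max_\sigma\|\sigma_m^{a_m}\cdots\sigma_1^{a_1}\Psi\|,
\]
where $\sigma_j$ runs over the even density matrices on $X_j$. With $D_j\coloneqq q^{|X_j|}$, we have $\log N(\Psi)=\lim_{\eta\downarrow0}\mF_\eta$ for
\begin{equation}\label{eq:F}
\mF_\eta\coloneqq\max_\sigma\Big\{\log\|\sigma_m^{a_m}\cdots\sigma_1^{a_1}\Psi\|+\eta\sum_j\frac{a_j}{D_j}\Tr\log\sigma_j\Big\}.
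\end{equation}
The added terms are nonpositive and force maximizers to be invertible.

\begin{lemma}\label{lem:filter}
Let $0<\eta\le1$ and let $\sigma$ be a maximizer in \eqref{eq:F}. Let $\phi$ be the normalization of $\sigma_m^{a_m}\cdots\sigma_1^{a_1}\Psi$, with marginals $\rho_j$. Then $\sigma_j=(\rho_j+\eta/D_j)/(1+\eta)$. In particular Lemma~\ref{lem:threelines} applies.
\end{lemma}
\begin{proof}
We argue by downward induction on $j$. The factors with larger index cancel as in the previous proof. So a variation $\dot T$ of $T=\sigma_j^{a_j}$ changes the first term in \eqref{eq:F} at the rate $\Re\Tr(\rho_j\dot TT^{-1})$. Taking $\dot T=\ii[A,T]$ for all even self-adjoint $A$ shows that $T^{-1}\rho_jT$ is self-adjoint, that is, $[\rho_j,T^2]=0$. Varying the eigenvalues of $\sigma_j$ in a common eigenbasis of $\rho_j$, $\sigma_j$ and the parity shows that $(\rho_j+\eta/D_j)\sigma_j^{-1}$ is a scalar.
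\end{proof}

Let $R$ be large and let $\Lambda$ be a box of side $O(R)$. By a \emph{truncation} we mean an even self-adjoint bounded perturbation $\tilde H$ of the GNS Hamiltonian, together with finitely many self-adjoint \emph{terms} $V_i\in\mA^+_{Z_i}$, such that
\[
\tilde H\ge H-O(R^{-\infty}),\qquad\langle\Omega,\tilde H\Omega\rangle=O(R^{-\infty}),\qquad[\tilde H,A]=\sum_i[V_i,A]\quad\text{for }A\in\mA_\Lambda .
\]
By the min-max principle, $\tilde H$ has a simple lowest eigenvalue $\tilde E=O(R^{-\infty})$ with a gap of at least $g/2$, and an even unit eigenvector $\tilde\Omega=\Omega+O(R^{-\infty})$. Let $T\in\mA_\Lambda^+$ be invertible and let $\phi$ be the normalization of $T\tilde\Omega$. Then $(\tilde H-\tilde E)\phi=[\tilde H,T]T^{-1}\phi$, and therefore
\begin{equation}\label{eq:energy}
\frac g2\big(1-|\langle\phi,\tilde\Omega\rangle|^2\big)\le\mathcal E(\phi)\coloneqq\phi(\tilde H-\tilde E)=\sum_i\big(\phi(V_i)-\Re\phi(TV_iT^{-1})\big).
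\end{equation}
From now on $t\coloneqq R^{3/4}$. The next lemma is a version of the entanglement spread bounds in \cite{AHS,OAI}.

\begin{lemma}\label{lem:tails}
Let $X\subseteq\Lambda$. Suppose that the terms split by $X$ satisfy $|Z_i|\le R^{1/2}$ and $\sum\|V_i\||Z_i|^2\le R^{11/10}$. Then, for large $R$:
\begin{enumerate}
\item[(a)] There is a projection $\Pi\in\mA_X^+$ of rank at most $\e^{S(X)+t}$ with $\|(1-\Pi)\tilde\Omega\|\le\e^{-R^{1/6}}$.
\item[(b)] For every density matrix $\sigma$ on $X$, its spectral projection $\Pi_\sigma$ for the eigenvalues above $\e^{-S(X)+2t}$ satisfies $\|\Pi_\sigma\tilde\Omega\|\le\e^{-R^{1/6}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho$ be the marginal of $\tilde\Omega$ on $X$, so that $|S(\rho)-S(X)|\le1$. Put $f(u)\coloneqq\log\Tr\rho^{1+u}+uS(\rho)$. For $|u|\le cR^{-11/20}$ let $\phi$ be the normalization of $\rho^u\tilde\Omega$, with the power taken on the support. Let $\sigma$ be the marginal of $\phi$ plus a small multiple of the projection onto its kernel. Then $\phi$ is proportional to $\sigma^{u/(1+2u)}\tilde\Omega$, and \eqref{eq:energy} together with Lemma~\ref{lem:threelines} gives
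\[
\e^{2f(u)-f(2u)}=|\langle\phi,\tilde\Omega\rangle|^2\ge1-CR^{11/10}u^2 .
\]
Thus $f(2u)\le2f(u)+CR^{11/10}u^2$. Since $f(u)=o(u)$, iteration yields $f(u)\le CR^{11/10}u^2$. By Markov's inequality, the eigenvalues of $\rho$ outside $[\e^{-S(X)-t},\e^{-S(X)+t}]$ have total weight at most $C\e^{-cR^{1/5}}$. This proves (a). It also proves (b), because $\Pi_\sigma$ has rank at most $\e^{S(X)-2t}$.
\end{proof}

\begin{proposition}\label{prop:subvolume}
There is a $\gamma\in(0,1)$ such that $s(R')\le C(R'/R)^{2-\gamma}(s(R)+R)$ for all $R'\ge R\ge1$.
\end{proposition}
\begin{proof}
Let $Q\ni0$ be a square of side $R$. For an integer $K\ge4$ put
\[
m=KR,\qquad X_j=Q^{+j},\qquad a_j=\frac2{(R+j)\log K},
\]
so that $1\le\sum_ja_j\le4$. Expand each $H_x$ as in \eqref{eq:telescope}, and delete the terms of radius $n>R^{1/10}$ that meet $\Lambda=X_m$. For $R$ large, depending on $K$, this is a truncation, and Lemma~\ref{lem:tails} applies to $Q$, $X_j$ and $X_j\setminus Q$.

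Let $\mF^{(p)}_\eta$ be the quantity \eqref{eq:F} for $\Psi=\tilde\Omega$ and the first $p$ sets, and let $\sigma$ and $\phi$ belong to a maximizer. A term of radius $n$ at $x$ has norm $O(n^{-\infty})$, and the weights of the sets that split it add up to at most $Cn/((R+|x|)\log K)$. By \eqref{eq:energy} and Lemma~\ref{lem:threelines},
\[
\mathcal E(\phi)\le\frac C{(\log K)^2}\sum_{|x|\le CKR}\frac1{(R+|x|)^2}\le\frac C{\log K}.
\]
Fix $K$ so large that $1-|\langle\phi,\tilde\Omega\rangle|^2\le\frac1{16}$. Lemma~\ref{lem:tails}(b) gives $\|\Pi_{\sigma_p}\phi\|\le\frac12$, and hence $\|\sigma_p^{-a_p}\phi\|\ge\frac12\e^{a_p(S(X_p)-2t)}$. Removing the last filter shows that $\mF_\eta^{(p)}\le\mF_\eta^{(p-1)}-\log\|\sigma_p^{-a_p}\phi\|$. Summing over $p$, we get
\[
\log N(\tilde\Omega)\le-\sum_ja_jS(X_j)+CR .
\]
For a lower bound, let $\Pi$ and $\Pi_j$ be the projections of Lemma~\ref{lem:tails}(a) for $Q$ and for $X_j\setminus Q$. Since $\|\Pi\,\Pi_m\cdots\Pi_1\tilde\Omega\|\ge\frac12$, some even rank-one projection $\pi\le\Pi$ in $\mA_Q$ satisfies $\|\pi\,\Pi_m\cdots\Pi_1\tilde\Omega\|\ge\frac12\e^{-(S(Q)+t)/2}$. The choice $\sigma_j=\pi\Pi_j/\operatorname{rank}\Pi_j$ gives
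\[
\log N(\tilde\Omega)\ge-\tfrac12S(Q)-\sum_ja_jS(X_j\setminus Q)-CR .
\]
Comparing the two bounds and using \eqref{eq:ssa}, we find $S(Q|X_m\setminus Q)\le\frac12s(R)+CR$. With $K'=2K+1$, the set $X_m\setminus Q$ consists of $K'^2-1$ translates of $Q$. Hence
\[
s(K'R)\le(K'^2-\tfrac12)\,s(R)+CR ,
\]
and after enlarging $C$ this holds for all $R\ge1$. Define $\gamma$ by $K'^{2-\gamma}=K'^2-\frac12$, iterate, and use that $s$ is nondecreasing.
\end{proof}

\section{Decoupling across a Thin Corridor}\label{app:decoupling}

\begin{proposition}\label{prop:decoupling}
There is an $\eps\in(0,\frac1{10})$ such that the following holds for large $R$, with $r\coloneqq\lceil R^\eps\rceil$ and $w\coloneqq\lfloor R/r\rfloor$. If $Q_1,Q_2\subseteq B_R$ and $\dist(Q_1,Q_2)\ge20w$, then
\[
S(Q_1)+S(Q_2)-S(Q_1\cup Q_2)\le C\,\frac{s(R)+R}r .
\]
\end{proposition}

We will place filters of total weight $r^3$ in a corridor of width $w$. Lemma~\ref{lem:threelines} then bounds their energy cost only by a power of $r$, which is far above the gap. However, Proposition~\ref{prop:subvolume} implies that, for well-chosen sets $X_j$, the filters act to leading order like a sum of known local operators. We cancel that sum by a counterterm.

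Call an invertible even density matrix $\rho$ on a disjoint union $Z\cup Y$ \emph{$Z$-regular} if $\rho\ge R^{-100}\E_Y\rho$. Let $\rho_Y$ be its marginal on $Y$, and put $\kappa(\rho)\coloneqq\log\rho_Y-\log\rho$. Mixing first with the tracial state and then with the image under $\E_Y$ shows that every even density matrix is within $4R^{-100}$ of a $Z$-regular one in trace norm.

\begin{lemma}\label{lem:modular}
Let $\rho$ be $Z$-regular, $\kappa=\kappa(\rho)$ and $\lambda=C(|Z|+\log R)$.
\begin{enumerate}
\item[(a)] We have $\|\kappa\|\le\lambda$ and $\|\rho_Y^{\ii u}\rho^{-\ii u}-1-\ii u\kappa\|\le C\lambda^2u^2$ for real $u$.
\item[(b)] Every even state $\psi$ satisfies $\psi(\kappa)\ge S_\psi(Z|Y)$, with equality if its marginal is $\rho$. If $\rho'$ is $Z$-regular on $Z\cup Y'$ and $Y'\cap Y=\emptyset$, then $\kappa(\rho)+\kappa(\rho')\ge0$.
\item[(c)] For every invertible density matrix $\sigma$ and $|u|\le1$, we have $\|(\rho^{\ii u}-\sigma^{\ii u})\sigma^{1/2}\|_2\le C\|\rho-\sigma\|_1^{1/2}$.
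\end{enumerate}
\end{lemma}
\begin{proof}
(a) Averaging over monomials gives $\rho\le q^{2|Z|}\E_Y\rho=q^{|Z|}\rho_Y$. With regularity, $\e^{-\lambda}\rho_Y\le\rho\le\e^\lambda\rho_Y$. The first bound follows since the logarithm is operator monotone. The three-lines theorem gives $\|\rho_Y^z\rho^{-z}\|\le\e^{\lambda|\Re z|}$ for $|\Re z|\le\frac12$, and Cauchy's estimates give the second bound.

(b) The first inequality is monotonicity of the relative entropy. The second follows from it and \eqref{eq:ssa}. It is the operator form of weak monotonicity found in \cite{LKH}.

(c) The function $x\mapsto x^{1+2\ii u}$ is Lipschitz on $[0,\infty)$, and hence Lipschitz in Hilbert--Schmidt norm on positive matrices. So the left side is at most $C\|\rho^{1/2}-\sigma^{1/2}\|_2$, and the Powers--St{\o}rmer inequality applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decoupling}]
Put
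\[
\ell\coloneqq\lceil r^{40/\gamma}\rceil,\qquad L\coloneqq\ell^6,\qquad m\coloneqq\lfloor w/(10r)\rfloor,\qquad a_*\coloneqq r^3/m\le Cr^5/R .
\]
The symbol $\PP$ stands for a bound $CL^p$ with a numerical exponent $p$, which may change from line to line. Only finitely many such bounds occur. We fix $\eps$ so small that all of them are below $R^{1/100}$ for large $R$. Quantities of size $O(R^{-\infty})$ are called \emph{negligible}.

\emph{Step 1: positive terms.} Let $b_x\coloneqq|h_x|^{1/2}$. Then $b_x\Omega=0$. The norms $\|b_x\|_{\nu,x}$ are bounded, because $\|A^{1/4}-A'^{1/4}\|\le\|A-A'\|^{1/4}$ for positive operators. Since $b_x^2\ge h_x$, the interaction defined by $(b_x^2)_x$ satisfies \eqref{eq:gap}. We use it from now on in place of $H$, so that $H\xi=\sum_xb_x^2\xi$ for $\xi\in\mA_\infty\Omega$. Put $\tilde b_x\coloneqq\E_{B_r(x)}b_x$, which differs negligibly from $b_x$.

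\emph{Step 2: the nested sets.} Enlarge $Q_1$ and $Q_2$ to unions of squares of a grid of mesh $w$. This only increases their mutual information. Put $U\coloneqq Q_1\cup Q_2$ and $\bar Q_i\coloneqq Q_i^{+3w}$. For a set $X$ and a site $x$, write $Z=X\cap B_r(x)$ and
\[
\Delta(x,X)\coloneqq S\big(Z\,\big|\,(X\cap B_\ell(x))\setminus Z\big)+S\big(Z\,\big|\,B_\ell(x)\setminus X\big)\in[0,Cr^2].
\]
For $j=1,\dots,m$, start from $X=U^{+10rj}$. As long as there is an $x$ such that $U^{+10rj}$ splits $B_r(x)$ and $\Delta(x,X)>\ell^{-\gamma/2}$, remove $B_r(x)$ from $X$. Call the final set $X_j$. Then $U^{+(10rj-2r)}\subseteq X_j\subseteq U^{+10rj}$, so all intermediate sets for all $j$ form a single chain.

To count the removals, cover $U^{+w}$ by $O(R^2/\ell^2)$ disjoint squares $M$ of side $\lfloor\ell/2\rfloor$. Extend the chain so that it descends from their union to $\emptyset$. To each step $X\to X\setminus Z$ and each $M$ assign the number
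\[
S\big(Z\cap M\,\big|\,(X\setminus Z)\cap M\big)+S\big(Z\cap M\,\big|\,M\setminus X\big)\ge0 .
\]
For fixed $M$ these numbers telescope to $2S(M)\le C\ell^{2-\gamma}$. For a fixed removal their sum over $M$ is at least $\Delta(x,X)$, by \eqref{eq:ssa}. Hence there are at most $CR^2\ell^{-\gamma/2}$ removals.

Call $x$ \emph{active} if some $X_j$ splits $B_r(x)$. This $j$ is unique, and we put $\Delta_x\coloneqq\Delta(x,X_j)$. Either $\Delta_x\le\ell^{-\gamma/2}$, or $B_r(x)$ meets a removed box. Therefore
\begin{equation}\label{eq:sumDelta}
\sum_{x\text{ active}}\Delta_x\le CR^2r^4\ell^{-\gamma/2}\le CR^2r^{-16}.
\end{equation}
Each of the sets $X_j$, $X_j\cap\bar Q_i$ and $\bar Q_i$ is a union of $O(r^2)$ rectangles bounded by $O(r)$ lattice lines, up to sites within distance $2r$ of these lines. So their entropies are at most $C\Sigma$, where
\[
\Sigma\coloneqq r^2(s(R)+R).
\]

\emph{Step 3: local modular operators.} For active $x$, consider the two conditional entropies in $\Delta_x$. Let $\kappa_x$ and $\kappa_x'$ be the operators $\kappa(\cdot)$ of $Z$-regular approximations of the two corresponding marginals of $\w$, and put $\Gamma_x\coloneqq\kappa_x+\kappa_x'$. For all other $x$ put $\kappa_x=\Gamma_x=0$. By Lemma~\ref{lem:modular} and Fannes' inequality, $0\le\Gamma_x\le Cr^2$ and $\w(\Gamma_x)\le\Delta_x+R^{-40}$.

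Let $x$ be active with index $j$ and let $\phi$ be a unit vector. Let $\rho$ be $Z$-regular on $X_j$ and within $CR^{-100}$ of the marginal of $\phi$. We claim that
\begin{equation}\label{eq:markov}
\|(\kappa(\rho)-\kappa_x)\phi\|^2\le Cr^2\phi(\Gamma_x)+R^{-30}.
\end{equation}
Indeed, by Fannes' inequality, \eqref{eq:ssa} and Lemma~\ref{lem:modular}(b),
\[
\phi(\kappa(\rho))\le S_\phi(Z|X_j\setminus Z)+R^{-40}\le\phi(\kappa_x)+R^{-40}.
\]
So $\kappa(\rho)+\kappa_x'$ and $\kappa_x+\kappa_x'$ are both positive operators of norm at most $Cr^2$ with expectation at most $\phi(\Gamma_x)+R^{-40}$. The bound $\|A\phi\|^2\le\|A\|\phi(A)$ for $A\ge0$ gives \eqref{eq:markov}.

\emph{Step 4: the counterterm.} Let $\rho^{(j)}$ be the marginal of $\w$ on $X_j$, mixed with the tracial state with weight $R^{-100}$. Put $K_j\coloneqq-\log\rho^{(j)}$, so that $\|K_j\|\le CR^2$. By the Schmidt decomposition, $K_j\Omega=K_j'\Omega$ for some $K_j'$ in the commutant of $\mA_{X_j}$ with $\|K_j'\|\le\|K_j\|$. If $X_j$ does not split $B_n(x)$, then $\E_{B_n(x)}b_x$ commutes with $K_j$ or with $K_j'$, and so $\|b_xK_j\Omega\|\le R^2O(n^{-\infty})$.

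If $x$ is active with index $j$, put $\rho=(1-R^{-100})\rho^{(j)}+R^{-100}\E_{X_j\setminus Z}\rho^{(j)}$ and write
\[
K_j=\kappa(\rho)-\log\rho_{X_j\setminus Z}+(\log\rho-\log\rho^{(j)}).
\]
The second term commutes with $\tilde b_x$, so it contributes negligibly to $b_xK_j\Omega$. The third term lies between $-2R^{-100}$ and $CR^2$ and has nonpositive expectation in $\rho^{(j)}$. It therefore maps $\Omega$ to a vector of norm at most $R^{-40}$. Together with \eqref{eq:markov} and \eqref{eq:sumDelta}, this shows that $\xi=\sum_jK_j\Omega$ satisfies
\begin{equation}\label{eq:leastsquares}
\sum_x\|b_x\xi-b_x\kappa_x\Omega\|^2\le CR^2r^{-14}.
\end{equation}
For active $y$ let $k_y\coloneqq\mJ(b_y^2\kappa_y)+\mJ(b_y^2\kappa_y)^*$. Then $\|k_y\|\le Cr^2$, and by \eqref{eq:spectral} we have $\w(k_y)=0$ and $Hk_y\Omega=b_y^2\kappa_y\Omega$. Thus $\xi=\sum_yk_y\Omega$ solves the normal equation for minimizing the left side of \eqref{eq:leastsquares}, and so it satisfies \eqref{eq:leastsquares} as well.

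Replace $k_y$ by $\E_{B_{2\ell}(y)}k_y$, a negligible change by Lemma~\ref{lem:local}. Discard it unless $B_{2\ell}(y)$ lies in a single square $M$ of a fixed grid of mesh $L$. The remaining sum has the form $k=\sum_Mk_M$ with self-adjoint $k_M\in\mA_M^+$ of norm at most $\PP$, and each $\w(k_M)$ is negligible. Up to negligible errors, discarding affects $O(R^2\ell/L)$ of the vectors $b_x\xi$, each by at most $C\ell^2r^2$. So \eqref{eq:leastsquares} also holds for $\xi=k\Omega$. Define
\[
e_x\coloneqq\tilde b_x\kappa_x-[\tilde b_x,k]\in\mA^+_{B_{5\ell}(x)} .
\]
From here on, sums over $x$ run over $U^{+2w}$. We have shown that
\begin{equation}\label{eq:residual}
\sum_x\big(\w(e_x^*e_x)+r^2\w(\Gamma_x)\big)\le CR^2r^{-14}.
\end{equation}

\emph{Step 5: the Hamiltonian.} Let $\mathcal O$ be the family of the $O(R^2)$ operators $\Gamma_x$, $e_x^*e_x$ and $k_M$. Each $A\in\mathcal O$ is supported in a box of radius $L$. Let $A_1$ and $A_2$ be the images of $A-\w(A)-A^\uparrow$ and of $(A^\uparrow)^*$ under the conditional expectation onto the concentric box of radius $2L$. Then $A-\w(A)=A_1+A_2^*$, the norms $\|A_i\|$ are at most $\PP$, and the vectors $A_i\Omega$ are negligible.

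Take $\Lambda=B_{2R}$. Replace $b_x^2$ by $\tilde b_x^2$ for $x\in\Lambda^{+r}$ and by $\E_{\Lambda^c}b_x^2$ for all other $x$. Then add the \emph{penalty terms} $R^{-1/10}A_i^*A_i$ for $A\in\mathcal O$ and $i=1,2$. This defines a truncation $\tilde H$. Each of the sets listed at the end of Step~2 splits at most $\PP R$ terms, so Lemma~\ref{lem:tails} applies to it.

Now pass to $\mH\otimes\mH$, with $\hat H\coloneqq\tilde H\otimes1+1\otimes\tilde H$ and $\hat\Omega\coloneqq\tilde\Omega\otimes\tilde\Omega$. Represent $\mA_{\bar Q_1\cup\bar Q_2}$ by letting $\mA_{\bar Q_1}$ act on the first factor and $\mA_{\bar Q_2}$ on the second, where odd elements of the latter also carry the parity operator of the first factor. The commutator of $\hat H$ with elements of $\mA_{U^{+2w}}$ is given by the same terms as before. Hence \eqref{eq:energy} and Lemmas~\ref{lem:threelines}--\ref{lem:tails} hold for $(\hat H,\hat\Omega)$ within $U^{+2w}$, with $S(X)$ replaced by
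\[
\hat S(X)\coloneqq S(X\cap\bar Q_1)+S(X\cap\bar Q_2).
\]
Steps 6--8 take place in this representation.

\emph{Step 6: a rough energy bound.} Let $0<a\le a_*$ and $\eta\le R^{-100}$. Let $\mF_\eta(a)$ be the quantity \eqref{eq:F} with all weights equal to $a$ and with $\Psi=\e^{ak}\hat\Omega$. Let $\sigma$ and $\phi$ belong to a maximizer, and put
\[
T(z)\coloneqq\sigma_m^z\cdots\sigma_1^z\,\e^{zk},\qquad F_A(z)\coloneqq\phi\big(T(z)AT(z)^{-1}\big).
\]
Let $A$ be supported in a box of radius $2L$. Then $\e^{zk}A\e^{-zk}$ is supported in a set of diameter $O(L)$, which is split by $O(L)$ of the $X_j$. By Lemma~\ref{lem:threelines},
\begin{equation}\label{eq:disc}
|F_A(z)|\le4\|A\|\qquad\text{for }|z|\le1/\PP .
\end{equation}
For $A=A^*$, the even Taylor coefficients of $F_A$ are real and the odd ones are imaginary. So a term $V_i$ contributes at most $\PP a^2\|V_i\|$ to \eqref{eq:energy}. It follows that $\mathcal E(\phi)\le\PP$, and that the penalty terms contribute at most $\PP R^{-1/10}$ in total. Since all terms of $\hat H$ are positive, the Cauchy--Schwarz inequality gives
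\begin{equation}\label{eq:rough}
\sum_x\|\tilde b_x\phi\|^2\le\PP,\qquad\sum_{A\in\mathcal O}|\phi(A)-\w(A)|\le\sum_{A\in\mathcal O}\big(\|A_1\phi\|+\|A_2\phi\|\big)\le\PP R^{21/20}.
\end{equation}
The same argument without filters gives \eqref{eq:rough} for the normalization $\phi_u$ of $\e^{uk}\hat\Omega$, for $|u|\le6a_*$. Since $\partial_u\log\|\e^{uk}\hat\Omega\|=\phi_u(k)$, we obtain
\begin{equation}\label{eq:herbst}
\log\|\e^{uk}\hat\Omega\|\le\PP R^{1/20}\qquad\text{for }|u|\le6a_* .
\end{equation}

\emph{Step 7: the cancellation.} We show that in fact
\begin{equation}\label{eq:fine}
\mathcal E(\phi)\le Cr^{-4}.
\end{equation}
Fix $x$, and write $b=\tilde b_x$ and $F=F_{b^2}$. Let $\tau=\pm R^{-1/4}$ and $\chi_j\coloneqq\sigma_{j+1}^{-\ii\tau}\cdots\sigma_m^{-\ii\tau}\phi$. Then $\chi_m=\phi$, the vector $\chi_j$ has the same marginal on $X_j$ as $\phi$, and
\begin{equation}\label{eq:start}
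F(\ii\tau)^{1/2}=\|b\,\e^{-\ii\tau k}\chi_0\|=\|(b-\ii\tau[b,k])\chi_0\|+O(\PP\tau^2).
\end{equation}
We remove the factors $\sigma_j^{-\ii\tau}$ from $\chi_0$ one at a time, beginning with $j=1$. If $X_j$ does not split $B_{5\ell}(x)$, then $\|A\chi_{j-1}\|=\|A\chi_j\|$ for all $A\in\mA_{B_{5\ell}(x)}$. For each of the at most $\PP$ other indices, put $Y=X_j\setminus B_r(x)$, $Y'=X_j\setminus B_{5\ell}(x)$ and
\[
\rho=(1-2R^{-100})\sigma_j+R^{-100}(\E_Y\sigma_j+\E_{Y'}\sigma_j).
\]
Then $\rho$ is $(X_j\setminus Y)$-regular and $\rho_Y$ is $(Y\setminus Y')$-regular. Let $\kappa^{(j)}\coloneqq\log\rho_Y-\log\rho$. We claim that, for $|u|\le1$ and $A\in\mA_{B_{5\ell}(x)}$ with $\|A\|\le\PP$,
\begin{equation}\label{eq:peel}
\|(b+uA)\sigma_j^{-\ii u}\chi_j\|=\|(b+uA+\ii u\,b\kappa^{(j)})\chi_j\|+O(\PP u^2+R^{-40}).
\end{equation}
By Lemma~\ref{lem:modular}(c) and $\rho_j\le2\sigma_j$, we may replace $\sigma_j^{-\ii u}$ by
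\[
\rho^{-\ii u}=\rho_{Y'}^{-\ii u}\,\big(\rho_{Y'}^{\ii u}\rho_Y^{-\ii u}\big)\,\big(\rho_Y^{\ii u}\rho^{-\ii u}\big).
\]
The first of these three unitaries commutes with $b+uA$. The second commutes with $b$ and equals $1+O(\PP|u|)$. The third equals $1+\ii u\kappa^{(j)}+O(\PP u^2)$. This proves \eqref{eq:peel}. With $A=0$ and $u=\tau$, it shows that $\|b\chi_j\|\le\|b\phi\|+\PP|\tau|$ for all $j$.

There are three cases for the new term $\ii\tau b\kappa^{(j)}\chi_j$.
\begin{itemize}
\item If $X_j$ is disjoint from $B_r(x)$, then $\kappa^{(j)}=0$.
\item If $X_j$ contains $B_r(x)$, then $\|b\sigma_j^{-\ii u}\chi_j\|=\|b\chi_j\|$ for all $u$. So \eqref{eq:peel} with $A=0$ and $u=|\tau|^{1/2}$ gives $|\tau|\,\|b\kappa^{(j)}\chi_j\|\le\|b\phi\|+\PP|\tau|^{3/2}$, and we drop the term at this cost.
\item If $X_j$ splits $B_r(x)$, we replace $\kappa^{(j)}$ by $\kappa_x$. Both lie in $\mA_{X_j}$, so the cost is bounded by \eqref{eq:markov} for $\phi$. This case occurs at most once.
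\end{itemize}
After each step the operator in front is again of the form $b+\tau A$ with $A\in\mA_{B_{5\ell}(x)}$. At the end it is $b+\ii\tau e_x$. Thus \eqref{eq:start} leads to
\[
F(\ii\tau)\le C\tau^2\big(\phi(e_x^*e_x)+r^2\phi(\Gamma_x)\big)+\PP\big(\|b\phi\|^2+|\tau|^3\big).
\]
Let $c_2$ be the second Taylor coefficient of $F$. By \eqref{eq:disc},
\[
F(0)-\Re F(a)=-c_2a^2+O(\PP a^4),\qquad\tfrac12\big(F(\ii\tau)+F(-\ii\tau)\big)=F(0)-c_2\tau^2+O(\PP\tau^4).
\]
Since $F(0)\ge0$, the contribution of $b^2$ to \eqref{eq:energy} is at most
\[
Ca^2\big(\phi(e_x^*e_x)+r^2\phi(\Gamma_x)\big)+\PP a^2\big(R^{1/2}\|b\phi\|^2+R^{-1/4}\big).
\]
We sum over $x$, use \eqref{eq:rough} and \eqref{eq:residual}, and add the contribution of the penalty terms. As $a^2R^2\le Cr^{10}$, the result is $\mathcal E(\phi)\le Cr^{-4}+\PP R^{-1/10}$, which proves \eqref{eq:fine}.

\emph{Step 8: upper bound on $N$.} By \eqref{eq:fine}, \eqref{eq:energy} and Lemma~\ref{lem:tails}(b), we have $\|\Pi_{\sigma_j}\phi\|^2\le Cr^{-4}$. Hence
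\[
-\phi(\log\sigma_j)\ge\hat S(X_j)-2t-Cr^{-4}\Sigma .
\]
Also $|F_k(a)|\le|\phi(k)|+\PP aR^2\le\PP R^{21/20}$, by \eqref{eq:disc} for each $k_M$ and by \eqref{eq:rough}. For $a$ in a compact subset of $(0,a_*]$, the maximizers stay in a compact set of invertible matrices. So $\mF_\eta$ is locally Lipschitz. Where it is differentiable, its derivative is the partial derivative in $a$ at a maximizer, and therefore
\[
\mF_\eta'(a)\le\sum_j\phi(\log\sigma_j)+\Re F_k(a).
\]
We integrate over $a$, using $\mF_\eta(a)\le a\|k\|$ near $a=0$ and $a_*m=r^3$. Letting $\eta\to0$ gives, for the weights $a_*$,
\begin{equation}\label{eq:upper}
\log N(\e^{a_*k}\hat\Omega)\le-a_*\sum_j\hat S(X_j)+C\Sigma .
\end{equation}

\emph{Step 9: lower bound on $N$.} Write $k=k^{(1)}+k^{(2)}$ with $k^{(i)}\in\mA_{\bar Q_i}$. The norm in \eqref{eq:herbst} is the product of the two norms $\|\e^{uk^{(i)}}\tilde\Omega\|$, and each of them is at least $\frac12$ by Jensen's inequality. With the Cauchy--Schwarz inequality we obtain, in the single copy $\mH$,
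\begin{equation}\label{eq:moments}
\tfrac12\le\|\e^{uk^{(1)}+u'k^{(2)}}\tilde\Omega\|\le\e^{R^{1/10}}\qquad\text{for }|u|,|u'|\le3a_* .
\end{equation}
Let $k'$ be one of $k^{(1)},k^{(2)},k$, and let $X$ be one of the sets $X_j$, $\bar Q_i$. We claim that $\e^{a_*k'}\tilde\Omega$ is within $\delta\coloneqq\e^{-R^{1/9}}$ of a vector whose Schmidt rank across $X$ is at most $\e^{S(X)+2t}$. Let $p$ be the Taylor polynomial of the exponential of degree $n=\lceil R^{1/8}\rceil$, and let $\Pi$ be as in Lemma~\ref{lem:tails}(a). We have $|\e^y-p(y)|\le2^{-n}\e^{3|y|}$ and $\|p(a_*k')\|\le R^{3n}$. So \eqref{eq:moments} shows that $p(a_*k')\Pi\tilde\Omega$ is within $\delta$ of $\e^{a_*k'}\tilde\Omega$. Moreover $k'$ is a linear combination of at most $\e^\PP$ monomials, so $p(a_*k')$ multiplies Schmidt ranks by at most $\e^{\PP n}\le\e^t$. This proves the claim.

Put $\Psi_i\coloneqq\e^{a_*k^{(i)}}\tilde\Omega$ and $\Psi\coloneqq\e^{a_*k}\tilde\Omega$. Let $\psi_i$ be the unnormalized marginal of $\Psi_i$ on $\bar Q_i$, and let $\pi_i$ be its spectral projection for the eigenvalues above $\e^{-S(\bar Q_i)-3t}$. The claim gives $\|(1-\pi_i)\Psi_i\|^2\le\delta^2+\e^{-t}$. Hence
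\[
\|(1-\pi_1)\Psi\|^2=\big\langle(1-\pi_1)\Psi_1,\e^{2a_*k^{(2)}}\Psi_1\big\rangle\le2\delta\,\e^{R^{1/10}},
\]
and likewise for $\pi_2$. So the normalization $\xi$ of $\pi_1\pi_2\Psi$ differs negligibly from that of $\Psi$. Its marginal on $\bar Q_1\cup\bar Q_2$ is bounded by $\pi_1\pi_2\le\e^{C\Sigma}\psi_1\psi_2$, and $\psi_1\psi_2$ is the marginal of $\e^{a_*k}\hat\Omega=\Psi_1\otimes\Psi_2$. Consequently $N(\e^{a_*k}\hat\Omega)\ge\e^{-C\Sigma}N(\xi)$.

By the claim for $k'=k$, the marginal of $\Psi$ on $X_j$ provides an even projection $\Pi_j$ of rank at most $\e^{S(X_j)+2t}$ for which $(1-\Pi_j)\xi$ is negligible. Then $\|\Pi_m\cdots\Pi_1\xi\|\ge\frac12$, and the choice $\sigma_j=\Pi_j/\operatorname{rank}\Pi_j$ gives
\begin{equation}\label{eq:lower}
\log N(\e^{a_*k}\hat\Omega)\ge-a_*\sum_jS(X_j)-C\Sigma .
\end{equation}
By \eqref{eq:upper} and \eqref{eq:lower}, $a_*\sum_j\big(\hat S(X_j)-S(X_j)\big)\le C\Sigma$. Since $X_j\supseteq U$, each summand is at least the mutual information of $Q_1$ and $Q_2$. As $a_*m=r^3$, this mutual information is at most $C\Sigma/r^3$.
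\end{proof}

\section{Proof of Proposition \ref{prop:area}}

Let $n$ be large, $p\coloneqq\lceil n^{\eps/4}\rceil$ and $R\coloneqq10np$. Let $r$ and $w$ be as in Proposition~\ref{prop:decoupling}, and put
\[
v\coloneqq20w\le n^{1-\eps/2},\qquad E\coloneqq p^{-\gamma}(s(n)+n)+s(v).
\]
Proposition~\ref{prop:subvolume} gives $s(R)+R\le Cp^2E$, and $r\ge p^2$. By Proposition~\ref{prop:decoupling}, the entropy of a union of $j$ subsets of $B_R$ at mutual distances at least $v$ is therefore the sum of their entropies up to $O(jE)$. Removing a $v\times v$ square from a set changes its entropy by at most $s(v)\le E$.

Let $a,b\in[n,4n]$. Divide a rectangle of size $p(a+v)\times p(b+v)$ in $B_R$ into $p^2$ cells of size $a\times b$ and corridors of width $v$ between them. The whole rectangle has entropy $O(p^2E)$. By \eqref{eq:ssa}, the union of the cells and the union of the corridors thus have the same entropy up to $O(p^2E)$. The corridors consist of $p^2$ bars of size $a\times v$, $p^2$ bars of size $v\times b$, and $p^2$ squares of side $v$. After we remove these squares, and one further square at each end of each bar, the pieces are at mutual distance at least $v$. Dividing by $p^2$, we obtain
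\begin{equation}\label{eq:bars}
S(a,b)=S(a,v)+S(v,b)+O(E).
\end{equation}
For $a=b=n$, subadditivity turns this into $s(n)/n\le Cs(v)/v+1$. After $O(\log\log n)$ iterations we reach a bounded scale, so $s(n)\le Cn(\log n)^C$. Hence $E\le Cn^{1-\eps_0}$ with $\eps_0\coloneqq\eps\gamma/5$.

Removing a square from the middle of a bar shows that $S(2a,v)=2S(a,v)+O(E)$ for $a\in\{n,2n\}$. By concavity, $S(a,v)/a$ is nonincreasing in $a$. Therefore $S(a,v)=\frac anS(n,v)+O(E)$ for all $a\in[n,4n]$, and the same holds for $S(v,b)$. With \eqref{eq:bars} we get
\[
S(a,b)=\lambda_1(n)\,a+\lambda_2(n)\,b+O(n^{1-\eps_0})\qquad\text{for }a,b\in[n,4n].
\]
Let $n'\in[n,2n]$, and compare the formulas for $n$ and $n'$ at the points $(2n,2n)$, $(4n,2n)$ and $(2n,4n)$. This gives $|\lambda_i(n')-\lambda_i(n)|\le Cn^{-\eps_0}$. So $\lambda_i(n)$ converges to a limit $\lambda_i$ with $|\lambda_i(n)-\lambda_i|\le Cn^{-\eps_0}$. This proves the proposition for large $n$, and enlarging $C$ covers the remaining $n$. \qed

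\end{document}
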